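\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HD}{\mathsf{HD}}
\newcommand{\Ex}{\operatorname*{\mathbb{E}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sel}{\operatorname{sel}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}

\title{The Communication Cost of Fast Consensus:\\
Lower Bounds for Crash Faults and Set Agreement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomization lets $n$ synchronous processes reach consensus in about $\sqrt n$ rounds, even if an adaptive adversary crashes a constant fraction of them. The best known protocols of this speed send $\widetilde O(n^{3/2})$ messages, while the best known lower bound is $\Omega(n)$. Hajiaghayi, Kowalski and Olkowski (STOC 2022) gave protocols in which the number of rounds times the total communication is $\widetilde O(n^2)$, and left open whether such a trade-off is necessary.

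We prove that it is. Every protocol that tolerates $t\le n/2$ adaptive crashes, runs for $T$ rounds and sends $M$ messages satisfies
\[
T\cdot(M+t)=\Omega\bigl(t^2/\log(T+1)\bigr).
\]
For $t=\Theta(n)$, this determines the communication complexity of consensus up to polylogarithmic factors at every running time from $\widetilde O(\sqrt n)$ to $\widetilde O(n)$. Messages may be arbitrarily long, the protocol may err, and the adversary never looks at private coins.

The proof adapts the multiplicative tampering rule that Etesami, Mahloujifar and Mahmoody introduced for computational concentration of measure. We discount their potential function whenever a process speaks. As a result, the number of crashes needed to control a round depends on how many processes actually speak in it.

We also give a topological version of the argument. It shows that randomized $k$-set agreement requires $T\cdot(M+t)=\Omega(t^2/(k^3\log n))$, and requires $\Omega(t/\sqrt{k^3n\log n})$ rounds regardless of communication.
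\end{abstract}

\tableofcontents

\section{Introduction}

Consider $n$ processes that communicate in synchronous rounds over a complete network, each starting with an input bit. In the \emph{consensus} problem, all processes that do not fail must decide on the same bit, and that bit must be the input of some process. An adversary may \emph{crash} up to $t$ processes. It is \emph{adaptive}: it sees the messages of a round before it chooses whom to crash, and it selects which of a victim's last messages are delivered.

The time complexity of this problem is well understood. Deterministic protocols need $t+1$ rounds (see \cite{FL82,AT99}). For randomized protocols, Bar-Joseph and Ben-Or \cite{BB98} showed that $\Theta(\sqrt{n/\log n})$ rounds are necessary and sufficient when $t=\Theta(n)$.

Much less is known about communication. Amdur, Weber and Hadzilacos \cite{AWH92} proved that $\Omega(n)$ messages are needed. This cannot be improved if time is unrestricted, since a slow deterministic protocol uses only $O(n)$ messages \cite{GMY95}. It also cannot be improved against an oblivious adversary, where $O(n)$ bits and $O(\log n)$ rounds suffice \cite{GK10}. Fast protocols for the adaptive adversary have been far more expensive. The protocol of \cite{BB98} sends about $n^{5/2}$ messages. Hajiaghayi, Kowalski and Olkowski \cite{HKO22} reduced this to $\widetilde O(n^{3/2})$ bits in $\widetilde O(\sqrt n)$ rounds. They also showed that time can be traded for communication: the number of bits per process can be anywhere between $\polylog(n)$ and $\widetilde O(\sqrt n)$, with
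\begin{equation}\label{eq:HKO}
(\text{rounds})\times(\text{bits per process})=O(n\polylog n).
\end{equation}
As they pointed out, the best lower bound was $\Omega(1)$ bits per process. It was left open whether \eqref{eq:HKO} is optimal, and even whether consensus is possible with $\widetilde O(\sqrt n)$ rounds and $O(n)$ messages at once.

\subsection{Our Results}

We resolve this question by proving a lower bound that matches \eqref{eq:HKO} up to polylogarithmic factors.

\begin{theorem}[Main result]\label{thm:intro}
Let $1\le t\le n/2$. Suppose that for every input and every adaptive adversary that crashes at most $t$ processes, with probability at least $2/3$, a protocol reaches consensus within $T\ge1$ rounds and sends at most $M$ messages. Then
\[
T\cdot(M+t)\ \ge\ \frac{t^2}{272\ln(T+1)}.
\]
\end{theorem}

Theorem~\ref{thm:main} is a more general form of this statement. The restriction $t\le n/2$ costs only a constant, because a protocol that tolerates more crashes also tolerates $\lfloor n/2\rfloor$. By Markov's inequality, the same asymptotic bound holds for protocols that never err, with $T$ and $M$ standing for worst-case expectations.

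For $t=\Theta(n)$ and $T=o(n/\log n)$, the theorem gives $M=\Omega(n^2/(T\log n))$. So protocols with $\widetilde O(\sqrt n)$ rounds need $\widetilde\Omega(n^{3/2})$ messages, and protocols with $\widetilde O(n)$ messages need $\widetilde\Omega(n)$ rounds. To our knowledge, this is the first superlinear lower bound on the number of messages for randomized synchronous consensus under crash faults.

\subsubsection{Extensions}

\paragraph{Counting speakers.}
The proof counts \emph{speaking steps}, that is, pairs of a process and a round in which it sends anything at all. The bound therefore holds even if a process can broadcast an arbitrarily long message at unit cost.

\paragraph{Small success probability.}
Below the threshold of Theorem~\ref{thm:intro}, the probability of success decays exponentially. It is at most $(T+1)\exp(-t^2/(136\,T(M+t)))$.

\paragraph{Set agreement.}
In \emph{$k$-set agreement}, the inputs lie in $\{0,\dots,k\}$ and up to $k$ distinct decisions are allowed. Its deterministic round complexity is $\lfloor t/k\rfloor+1$ when $n\ge t+k+1$, by a topological argument of Chaudhuri, Herlihy, Lynch and Tuttle \cite{CHLT00}. Randomized set agreement has been studied from the algorithmic side, for example in shared memory \cite{Cen10}. We know of no polynomial round lower bound for randomized synchronous protocols, even for $k=2$. We prove that
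\[
T\cdot(M+t)=\Omega\Bigl(\frac{t^2}{k^3\log n}\Bigr)
\qquad\text{and}\qquad
T=\Omega\Bigl(\frac{t}{\sqrt{k^3n\log n}}\Bigr).
\]
Thus, for fixed $k$ and $t=\Theta(n)$, both lower bounds for consensus carry over to set agreement. See Theorem~\ref{thm:set}.

\subsubsection{Relation to Earlier Lower Bounds}

The closest earlier result is a later theorem of Hajiaghayi, Kowalski and Olkowski \cite{HKO24}. Building on \cite{BB98}, they show that for $t=\Theta(n)$, a protocol making $R$ calls to its random source needs $\Omega(n^2/(\max\{R,n\}\log n))$ rounds. This does not bound communication, because a protocol can toss many coins and send few messages. Theorem~\ref{thm:main} yields both their bound and that of \cite{BB98} (Remark~\ref{rem:recover}).

For Byzantine faults, $\Omega(t^2)$ messages are needed regardless of time, both deterministically \cite{DR85} and against a strongly adaptive adversary \cite{ACD+19}. Those proofs use faulty processes that keep running while dropping messages, and by \cite{GMY95} their conclusion is false for crashes. Efron \cite{Efr26} recently used concentration of measure to prove an $\Omega(t^2/(n\log n))$ round bound for Byzantine agreement. His adversary can replace the coins of a corrupted process, which a crash adversary cannot do.

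Our adversary, like that of \cite{BB98}, is computationally unbounded. We do not determine the exact polylogarithmic factor in \eqref{eq:HKO}, and we do not claim that the factor $k^3$ is optimal.

\subsection{Technical Overview}

\paragraph{The approach of \cite{BB98}.}
The random choices made in a round form a point of a product space. Two sets of noticeable probability in this space contain points at Hamming distance $\widetilde O(\sqrt n)$. If the processes on which these points differ are crashed, the two outcomes become identical. So a round cannot reliably separate outcomes that lead to $0$ from outcomes that lead to $1$, unless the adversary is denied $\widetilde O(\sqrt n)$ crashes in that round.

\paragraph{The challenge for message bounds.}
We would like to pay only about $\sqrt m$ crashes in a round with $m$ speakers. But the speakers are not known in advance. All $n$ processes may toss coins to decide whether to speak, and in a synchronous system silence carries information. A silent process may also store its coins for later use. Finally, $m$ is random, and its distribution depends on the adversary's earlier moves.

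\subsubsection{Our Approach}

\paragraph{Main step 1: discounting the multiplicative potential.}
We let the adversary see only messages, so that a stored coin matters only when it affects what is sent. A round is then still a product space, now with a distinguished value ``silent'' in each coordinate.

The algorithm MUCIO of Etesami, Mahloujifar and Mahmoody \cite{EMM20} moves a random point into a target set one coordinate at a time. It tracks the conditional probability $\hat f$ of reaching the set, and changes a coordinate when this improves $\hat f$ by a \emph{factor} $e^\lambda$. Their analysis controls $e^{\lambda\cdot(\text{changes})}/\hat f$, and loses a factor $e^{\lambda^2}$ at every coordinate. We observe that a coordinate that is silent with probability $1-p$ loses only $1+O(p\lambda^2)$. This loss is cancelled by multiplying the potential by $e^{-2\lambda^2}$ whenever the coordinate is \emph{not} silent. The number of changes is then about $\lambda m+1/\lambda$, up to a logarithm, where $m$ is the realized number of speakers.

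Concentration bounds that are sensitive to variance are classical \cite{McD98}. The form above is convenient because it is linear in $m$. Over $T$ rounds it sums to about $\lambda M+T/\lambda$ on every execution, and the best $\lambda$ gives $\sqrt{TM}$.

\paragraph{Main step 2: coloring the safe configurations.}
We define a game in which the adversary earns a fraction of a crash from every speaker. A configuration is \emph{safe} if the protocol can still succeed from it with noticeable probability. Working backward from the last round, we color the safe configurations by $0$ and $1$ so that configurations differing at one process get the same color. This is impossible if all inputs are safe. The step is a rearrangement of the valency argument of \cite{BB98}. It uses the standard device of withdrawing a crashed process's messages one at a time \cite{AT99,MR02}.

\subsubsection{From Paths to Simplices}
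For $k$-set agreement, the path from the all-$0$ input to the all-$1$ input becomes a $k$-dimensional simplex of configurations, as in \cite{CHLT00}. We must advance this simplex through each round while keeping \emph{every} point safe. A union bound over the simplex is too costly, since its triangulation gets finer in every round. We instead give independent coins to the vertices of a triangulation and apply the local lemma. Tampering moves each resulting outcome to a nearby good one, and crashes interpolate between these good outcomes.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
We write $[n]=\{1,\dots,n\}$ and $K=\{0,\dots,k\}$. The Hamming distance is $\HD$, and $x_{\le i}$ is the prefix $(x_1,\dots,x_i)$. When each coordinate has a distinguished value $\bot$, we write $|x|$ for the number of coordinates of $x$ that differ from $\bot$.

\begin{definition}[Protocols and adversaries]
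In each round, every live process chooses an \emph{action}, which specifies a message or no message for each recipient. The \emph{silent} action $\bot$ sends nothing. The adversary knows the inputs and all actions so far, including those of the current round. It may then crash some live processes and choose which of their messages in this round are delivered. All other messages are delivered, and a crashed process takes no further steps. A \emph{$t$-adversary} crashes at most $t$ processes in total.

A \emph{speaking step} is a pair of a process and a round such that the process is live at the start of the round and its action is not silent.
\end{definition}

An execution with $M$ messages has at most $M+t$ speaking steps. This is true even if we do not count the messages that a process sends in the round in which it crashes.

\begin{definition}[Success]
A protocol is a \emph{$(t,T,N,\delta)$-protocol} for $k$-set agreement if, for every input in $K^n$ and every $t$-adversary, the following all hold together with probability at least $\delta$.
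\begin{enumerate}
\item Every process that is live after round $T$ has decided on the input of some process.
\item These decisions take at most $k$ distinct values.
\item There are at most $N$ speaking steps in the first $T$ rounds.
\end{enumerate}
Consensus is the case $k=1$.
\end{definition}

\paragraph{Views and configurations.}
The \emph{view} of a process after round $j$ consists of its name, its input, its own actions, and the messages it has received. Its private coins are not included.

Fix an input and a deterministic adversary. A given history of actions occurs exactly when the random tape of each process is consistent with that process's own view. Conditioned on the history, the tapes are therefore independent, and the law of each depends only on the corresponding view. So we may assume that processes draw their actions independently, from distributions determined by their views. The same holds for their \emph{outputs} after round $T$, where an output is a decision or ``undecided''.

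We also assume that each action distribution has finite support. Countable supports can be truncated so as to change the success probability by an arbitrarily small amount against every adversary, and this does not affect our bounds.

A \emph{level-$j$ configuration} is an $n$-tuple $s$ in which $s_i$ is either a view of process $i$ after round $j$ or the symbol $\dagger$, meaning crashed. We write $P_s$ for the product distribution of the next actions, with crashed processes silent.

\medskip
The next two classical results are used only in Section~\ref{sec:set}.

\begin{lemma}[Local lemma; see \cite{AS16}]\label{lem:LLL}
Consider finitely many events, each of probability at most $p$ and each mutually independent of all but at most $d$ of the others. If $ep(d+1)\le1$, then with positive probability none of them occurs.
\end{lemma}

Let $\Delta$ be the simplex of probability vectors on $K$, and let $\supp p=\{c:p_c>0\}$.

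\begin{lemma}[Knaster--Kuratowski--Mazurkiewicz \cite{KKM29}]\label{lem:KKM}
Let $F_0,\dots,F_k\subseteq\Delta$ be closed. If every $p\in\Delta$ lies in $F_c$ for some $c\in\supp p$, then the sets $F_c$ have a common point.
\end{lemma}

\section{Tampering at a Cost Set by the Speakers}\label{sec:tamper}

In this section, $X=(X_1,\dots,X_n)$ has independent coordinates with finite supports. Each coordinate has a distinguished value $\bot$, which need not lie in its support.

\begin{theorem}\label{thm:tamper}
Let $\cS$ be a subset of the support of $X$ with $\Pr[X\in\cS]=\eps>0$, and let $0<\lambda\le1/4$. There is a map from the support of $X$ to $\cS$ such that the image $Y$ of $X$ satisfies
\[
\Ex\exp\bigl(\lambda\,\HD(X,Y)-2\lambda^2|X|\bigr)\le 1/\eps.
\]
Consequently, for every $\ell>0$,
\[
\Pr\bigl[\HD(X,Y)>2\lambda|X|+\ell/\lambda\bigr]\le e^{-\ell}/\eps.
\]
\end{theorem}

Define the partial expectations $\hat f(y_{\le i})=\Pr[(y_{\le i},X_{i+1},\dots,X_n)\in\cS]$. We use the following variant of the rule of \cite{EMM20}.

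\begin{construction}[Multiplicative tampering]\label{con:tamper}
Suppose $y_{\le i-1}$ has been chosen and $x_i$ is given. Put $g(a)=\hat f(y_{\le i-1},a)$, and let $a^*$ maximize $g$ over the support of $X_i$.
\begin{enumerate}
\item (Case 1) If $g(x_i)<e^{-\lambda}g(a^*)$, set $y_i=a^*$.
\item (Case 2) Otherwise, set $y_i=x_i$.
\end{enumerate}
\end{construction}

If $\hat f(y_{\le i-1})>0$, then $g(a^*)>0$, and so $\hat f(y_{\le i})>0$ in both cases. By induction $\hat f(y)>0$, which means that $y\in\cS$. Define the potential
\[
Z_i=\frac{\exp\bigl(\lambda\,\HD(X_{\le i},Y_{\le i})-2\lambda^2|X_{\le i}|\bigr)}{\hat f(Y_{\le i})}.
\]

\begin{claim}\label{clm:super}
For every $i\in[n]$, we have $\Ex[Z_i\mid X_{\le i-1}]\le Z_{i-1}$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:tamper} using Claim~\ref{clm:super}]
We have $Z_0=1/\eps$ and $\hat f(Y)=1$. So the first inequality is $\Ex Z_n\le Z_0$. The second follows by Markov's inequality.
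\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:super}]
Fix $X_{\le i-1}$, and put $u(a)=\max\{g(a),e^{-\lambda}g(a^*)\}$. Let $B$ be the indicator of $X_i\ne\bot$, and let $p=\Ex B$. In both cases of the construction,
\[
g(Y_i)\,e^{-\lambda\cdot\mathbf 1[Y_i\ne X_i]}=u(X_i).
\]
Let $X_i'$ be an independent copy of $X_i$, and put $R=u(X_i')/u(X_i)\in[e^{-\lambda},e^\lambda]$. Since $\hat f(Y_{\le i-1})=\Ex g(X_i')\le\Ex u(X_i')$, we get
\[
\Ex[Z_i/Z_{i-1}]\le\Ex\bigl[e^{-2\lambda^2B}R\bigr]
=\Ex R-(1-e^{-2\lambda^2})\Ex[BR].
\]
The variables $R$ and $1/R$ have the same law. Also, $R=1$ when $X_i=X_i'=\bot$, which has probability at least $1-2p$. Therefore
\[
\Ex R=\Ex\frac{R+1/R}{2}\le1+2p(\cosh\lambda-1)=1+pe^{-\lambda}(e^\lambda-1)^2.
\]
On the other hand, $\Ex[BR]\ge pe^{-\lambda}$. The claim follows because $(e^\lambda-1)^2\le1.3\lambda^2\le1-e^{-2\lambda^2}$ for $0<\lambda\le1/4$.
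\end{proof}

\begin{corollary}[Two large sets are close]\label{cor:two}
Let $0<\rho\le1$, and let $H$ and $H'$ each have probability greater than $\gamma>0$. Then there are $x\in H$ and $y\in H'$ with
\[
\HD(x,y)\le\rho\min\{|x|,|y|\}+16\ln(1/\gamma)/\rho.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:tamper} with $\cS=H'$, $\lambda=\rho/4$ and $\ell=2\ln(1/\gamma)$. The exceptional event has probability less than $\gamma$, so some $x\in H$ avoids it. Its image $y\in H'$ is at a distance $d\le\rho|x|/2+8\ln(1/\gamma)/\rho$. Substitute $|x|\le\min\{|x|,|y|\}+d$ and use $\rho d/2\le d/2$.
\end{proof}

\section{The Time--Communication Trade-off for Consensus}\label{sec:consensus}

\begin{theorem}\label{thm:main}
Let $1\le t\le n/2$, $T\ge1$ and $N\ge t$. Every $(t,T,N,\delta)$-protocol for consensus satisfies
\[
\delta\le(T+1)\exp\Bigl(-\frac{t^2}{136\,TN}\Bigr).
\]
\end{theorem}

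Theorem~\ref{thm:intro} follows by taking $N=M+t$ and $\delta=2/3$, because $\ln(\frac32(T+1))\le2\ln(T+1)$.

\begin{remark}[Earlier bounds as special cases]\label{rem:recover}
Every protocol has at most $nT$ speaking steps. Taking $N=nT$ gives $T=\Omega(t/\sqrt{n\log(2+t/\sqrt n)})$ for constant $\delta$, which is the bound of \cite{BB98}.

The proof uses nothing about silence except that each view has one distinguished action. We may include the coins tossed in a round in the action, thereby showing them to the adversary, and distinguish the action in which no coin is tossed. Then $N$ counts the steps that use randomness, and we recover the bound of \cite{HKO24} quoted above.
\end{remark}

\subsection{A Game in Which Speakers Pay for Crashes}\label{sec:game}

This subsection applies to every $k$. Fix a protocol, the numbers $t$ and $T$, and parameters $\rho,h,\eta>0$.

\begin{definition}[The crash game]
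In each of $T$ rounds, an action vector $x$ is drawn from $P_s$, where $s$ is the current configuration. A \emph{legal move} crashes at most $\rho|x|+h$ live processes and chooses which of their messages are delivered.

Let $I\subseteq K$ be nonempty. For a level-$T$ configuration $s$ with at least $n-t$ live processes, let $V_T^I(s)$ be the probability that their outputs all lie in $I$ and take at most $k$ values. If fewer processes are live, let $V_T^I(s)=0$. For $j<T$, let
\[
V_j^I(s)=\Ex_{x\gets P_s}\ \min_{\text{legal moves}}V_{j+1}^I(\text{resulting configuration}).
\]
\end{definition}

\begin{lemma}\label{lem:real}
Suppose $\rho N+Th\le t$. For a $(t,T,N,\delta)$-protocol, every initial configuration $s$ whose inputs lie in $I$ has $V_0^I(s)\ge\delta$.
\end{lemma}

\begin{proof}
Consider the $t$-adversary that always makes a minimizing legal move, with one exception. If that move would bring the total number of crashes above $t$, it \emph{quits} and crashes nobody from then on.

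Suppose it quits in round $j$, after $N_j$ speaking steps, counting those of round $j$. Then $\rho N_j+jh>t$, so $N_j>N$. Hence the adversary does not quit in any successful execution. A successful execution is therefore also a play of the game under the minimizing strategy. This play ends with at least $n-t$ live processes, whose outputs lie in $I$ and take at most $k$ values. Such plays have total probability $V_0^I(s)$.
\end{proof}

\begin{definition}[Safe and robust]
A level-$j$ configuration $s$ is \emph{$I$-safe} if $V_j^I(s)>(T-j+1)\eta$. For $j<T$, an action vector $x$ in the support of $P_s$ is \emph{$I$-robust for $s$} if every legal move leads to an $I$-safe configuration.
\end{definition}

Both properties are preserved when $I$ is enlarged. We omit $I$ when $I=K$.

\begin{lemma}\label{lem:robust}
If $s$ is $I$-safe at a level $j<T$, then its $I$-robust action vectors have probability greater than $\eta$.
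\end{lemma}

\begin{proof}
If $x$ is not $I$-robust, some legal move leads to a value of at most $(T-j)\eta$. So $V_j^I(s)\le\Pr[x\text{ is $I$-robust}]+(T-j)\eta$.
\end{proof}

\subsection{Coloring the Safe Configurations}

Now let $k=1$, and set
\[
\eta=\exp\Bigl(-\frac{t^2}{136\,TN}\Bigr),\qquad
\rho=\frac{t}{2N},\qquad
h=1+\frac{16\ln(2/\eta)}{\rho}.
\]
We may assume $\eta<1/2$, since otherwise Theorem~\ref{thm:main} is trivial. As $TN\ge t$, we have
\begin{equation}\label{eq:tlarge}
t\ge136\ln(1/\eta)>94\log_2(1/\eta)>94.
\end{equation}
Call two configurations of the same level \emph{adjacent} if they differ in at most one coordinate. In particular, each configuration is adjacent to itself.

\begin{claim}\label{clm:color}
For each $j\in\{0,\dots,T\}$, there is a map $\chi_j$ from the safe level-$j$ configurations to $\{0,1\}$ such that:
\begin{enumerate}
\item adjacent safe configurations have the same color;
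\item every $\{c\}$-safe configuration has color $c$.
\end{enumerate}
\end{claim}

\begin{proof}
We use backward induction on $j$. At each level we define when a bit is \emph{likely} for a safe configuration, and we check three facts.
\begin{enumerate}
\item[(a)] Every safe configuration has a likely bit.
\item[(b)] The bit $c$ is likely for every $\{c\}$-safe configuration.
\item[(c)] There are no adjacent safe $s,s'$ with $0$ likely for $s$ and $1$ likely for $s'$.
\end{enumerate}
By (c) with $s=s'$, the likely bit is unique. We take it as the color, and the claim follows at that level.

\medskip\noindent\emph{The last level.}
Call $c$ likely for $s$ if all live processes output $c$ with probability greater than $\eta/2$. Facts (a) and (b) follow from the definition of safety.

For (c), note that at least $n-t-1\ge t-1$ processes are live and have the same view in $s$ and $s'$. For each of them, one of the two bits is output with probability at most $1/2$. So there is a bit $c$ that at least $(t-1)/2$ of them output with probability at most $1/2$. By independence and \eqref{eq:tlarge}, in either configuration all live processes output $c$ with probability at most $2^{-(t-1)/2}\le\eta/2$. Thus $c$ is likely for neither.

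\medskip\noindent\emph{Earlier levels.}
Let $j<T$. For $D\subseteq[n]$, let $s[x,D]$ be the configuration obtained from $s$ and $x$ when the live members of $D$ crash, none of their messages is delivered, and nobody else crashes. We first show that
\begin{equation}\label{eq:chain}
\chi_{j+1}(s[x,D])=\chi_{j+1}(s[x,\emptyset])
\quad\text{if $x$ is robust for $s$ and $|D|\le\rho|x|+h$.}
\end{equation}
Handle the live members $i$ of $D$ one at a time. First crash $i$ while delivering all its messages, which changes only coordinate $i$. Then withdraw its messages one by one, each time changing at most the coordinate of the recipient. Every configuration in this sequence results from a legal move, so it is safe. Consecutive configurations are adjacent, and \eqref{eq:chain} follows.

Let $G_c(s)$ be the set of robust $x$ with $\chi_{j+1}(s[x,\emptyset])=c$. Call $c$ likely for $s$ if $P_s(G_c(s))>\eta/2$. Lemma~\ref{lem:robust} gives (a). It also gives (b), because every $\{c\}$-robust vector lies in $G_c(s)$ by the induction hypothesis.

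Suppose that (c) fails for $s$ and $s'$, which agree outside coordinate $i$. Outside that coordinate, $P_s$ and $P_{s'}$ are the same product distribution. The projections of $G_0(s)$ and $G_1(s')$ onto $[n]\setminus\{i\}$ both have probability greater than $\eta/2$. Apply Corollary~\ref{cor:two} to these projections, and extend the two resulting points to $x\in G_0(s)$ and $x'\in G_1(s')$. The set $D=\{i\}\cup\{q:x_q\ne x_q'\}$ then satisfies
\[
|D|\le\rho\min\{|x|,|x'|\}+h.
\]
Every process outside $D$ has the same entry in $s$ and $s'$, and the same action in $x$ and $x'$. Hence $s[x,D]=s'[x',D]$. By \eqref{eq:chain}, this configuration has both color $0$ and color $1$, a contradiction.
\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\eta<1/2$ and $\rho\le1$, we have $h\le34\ln(1/\eta)/\rho=t/(2T)$. Together with $\rho N=t/2$, this gives $\rho N+Th\le t$.

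Suppose $\delta>(T+1)\eta$. By Lemma~\ref{lem:real}, every initial configuration is safe, and the one in which all inputs equal $c$ is $\{c\}$-safe. Change the inputs from all $0$ to all $1$, one process at a time. By Claim~\ref{clm:color}, the color starts at $0$, ends at $1$, and never changes. This is a contradiction.
\end{proof}

\section{Lower Bounds for Randomized Set Agreement}\label{sec:set}

\begin{theorem}\label{thm:set}
Let $k\ge1$, $1\le t\le n/2$, $T\ge1$ and $N\ge t$. Every $(t,T,N,2/3)$-protocol for $k$-set agreement satisfies
\[
TN>\frac{t^2}{1280\,k^3\ln n}.
\]
\end{theorem}

The two bounds stated in the introduction follow by taking $N=M+t$ and $N=nT$.

Assume for contradiction that the inequality fails. Since $N\ge t$, we then have $T\le t$ and $t\ge1280k^3\ln n$. In particular $k+1\le n$ and $n\ge3$. We use the game of Section~\ref{sec:game} with
\[
\eta=\frac1{2(T+1)},\qquad
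\rho=\frac t{2N},\qquad
\lambda=\frac\rho{8k},\qquad
\ell=8k\ln n,\qquad
h=\frac{5k\ell}{\lambda}.
\]
Then $\eta\ge n^{-2}$ and $\lambda\le1/16$. Also $Th=640k^3TN\ln n/t\le t/2$, so Lemma~\ref{lem:real} applies.

\begin{definition}[Safe simplices]
A map from $\Delta$ to $n$-tuples is \emph{$d$-tame} if every point of $\Delta$ has a neighborhood on which all but at most $d$ coordinates of the map are constant. A \emph{safe simplex at level $j$} is a $k$-tame map $\sigma$ from $\Delta$ to level-$j$ configurations such that $\sigma(p)$ is $(\supp p)$-safe for every $p$.
\end{definition}

The theorem follows at once from the next three claims.

\begin{claim}\label{clm:start}
There is a safe simplex at level $0$.
\end{claim}

\begin{claim}\label{clm:step}
If there is a safe simplex at level $j<T$, then there is one at level $j+1$.
\end{claim}

\begin{claim}\label{clm:end}
There is no safe simplex at level $T$.
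\end{claim}

\subsection{The First and Last Levels}

Let $\beta$ be a probability vector on a finite linearly ordered set. For $i\in[n]$, let $\sel_i(\beta)$ be the first element $v$ such that $\sum_{v'\le v}\beta_{v'}>i/(n+1)$. This element has positive weight, and it is nondecreasing in $i$. The function $\sel_i$ is constant near $\beta$ unless $i/(n+1)$ is a partial sum of $\beta$. If $\beta$ has at most $k+1$ nonzero entries, then at most $k$ indices $i$ are exceptional in this way.

\begin{proof}[Proof of Claim~\ref{clm:start}]
Let $\sigma(p)$ give process $i$ the input $\sel_i(p)$. This map is $k$-tame, and all inputs lie in $\supp p$. By Lemma~\ref{lem:real}, $V_0^{\supp p}(\sigma(p))\ge2/3>(T+1)\eta$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:end}]
Let $m_c(s)$ be the expected number of live processes in $s$ that output $c$. Put $L=\ln((k+1)/\eta)\le3\ln n$.

Suppose $s$ is $I$-safe at level $T$. Then there is a set $J\subseteq I$ with $|J|\le k$ that contains all outputs with probability greater than $\eta/(k+1)$. Indeed, take $J=I$ if $I\ne K$, and otherwise use a union bound over the sets $K\setminus\{c\}$. By independence and $1-z\le e^{-z}$, the expected number of outputs outside $J$ is less than $L$. This has two consequences:
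\begin{enumerate}
\item some $c\in K$ has $m_c(s)<L$;
\item some $c\in I$ has $m_c(s)\ge(n-t-L)/k>L+k$.
\end{enumerate}
The last inequality uses $n-t\ge t\ge1280k^3\ln n$.

Now suppose $\sigma$ is a safe simplex at level $T$. Let $F_c$ be the closure of $\{p:m_c(\sigma(p))>L+k\}$. By the second consequence and Lemma~\ref{lem:KKM}, some point $p^*$ lies in every $F_c$. Configurations near $p^*$ differ from $\sigma(p^*)$ in at most $k$ coordinates, and each coordinate contributes between $0$ and $1$ to $m_c$. So $m_c(\sigma(p^*))>L$ for every $c$. This contradicts the first consequence.
\end{proof}

\subsection{Advancing a Safe Simplex by One Round}

\begin{proof}[Proof of Claim~\ref{clm:step}]
Let $\sigma$ be a safe simplex at level $j<T$.

\paragraph{Step 1: choosing the coins.}
Take a Freudenthal subdivision $\mathcal T$ of $\Delta$ \cite{Fre42}. Such subdivisions can be arbitrarily fine, and each vertex lies in at most $(k+1)!$ simplices of dimension $k$. By compactness, we may choose $\mathcal T$ so fine that, for every $p$, all but at most $k$ coordinates of $\sigma$ are constant on the union of the simplices containing $p$.

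Order the vertices of $\mathcal T$. Let $\beta(p)$ be the vector of barycentric coordinates of $p$, and put $v_i(p)=\sel_i(\beta(p))$. For every view, fix a function that turns a uniform seed in $[0,1]$ into an action with the prescribed distribution. The symbol $\dagger$ always yields $\bot$. Draw independent uniform seeds $\omega_i^v$ for all vertices $v$ and processes $i$. Define
\[
s(p)=\sigma(v_1(p)),\qquad
x_i(p)=\text{the action given by the entry $s_i(p)$ and the seed $\omega_i^{v_i(p)}$}.
\]
For each fixed $p$, the vector $x(p)$ has distribution $P_{s(p)}$.

Call $p$ \emph{good} if some vector $y$ that is $(\supp v_1(p))$-robust for $s(p)$ satisfies
\begin{equation}\label{eq:good}
\HD(x(p),y)\le2\lambda|x(p)|+\ell/\lambda.
\end{equation}
By Lemma~\ref{lem:robust} and Theorem~\ref{thm:tamper}, a fixed $p$ fails to be good with probability at most $e^{-\ell}/\eta\le n^{2-8k}$.

Whether $p$ is good depends on $p$ only through the nondecreasing sequence $(v_i(p))_{i\in[n]}$. Within one $k$-simplex of $\mathcal T$, this sequence takes at most $(n+1)^k\le n^{2k}$ values. So the event that a given $k$-simplex contains a point that is not good has probability at most $n^{2-6k}$. This event depends only on the seeds at the vertices of the simplex. Counting itself, the simplex shares a vertex with at most $(k+1)(k+1)!\le n^{k+1}$ simplices of dimension $k$. Since $e\cdot n^{2-6k}\cdot n^{k+1}\le1$, Lemma~\ref{lem:LLL} lets us fix the seeds so that every point of $\Delta$ is good.

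The map $p\mapsto\bigl((s_i(p),x_i(p))\bigr)_{i\in[n]}$ is $2k$-tame. To see this, let $p'$ range over a small neighborhood of $p$. Then $v_1(p')$ is a vertex of a simplex containing $p$, so at most $k$ coordinates of $s(p')$ vary. Moreover, at most $k$ of the selectors $v_i(p')$ vary.

\paragraph{Step 2: moving to robust actions.}
Take a second triangulation $\mathcal T'$ of $\Delta$. Choose it so fine that, on each of its simplices, all but at most $2k$ of the pairs $(s_i(p),x_i(p))$ are constant. For each vertex $w$ of $\mathcal T'$, write $s^w=s(w)$ and $x^w=x(w)$, and choose $y^w$ as in \eqref{eq:good}. Since $\supp v_1(w)\subseteq\supp w$, the vector $y^w$ is $(\supp w)$-robust for $s^w$. Call $a_i^w=(s_i^w,y_i^w)$ the \emph{label} of process $i$ at $w$.

Fix a simplex of $\mathcal T'$ and one of its vertices $w^*$. We claim that
\begin{equation}\label{eq:few}
\#\{i:\text{the labels $a_i^w$ differ among the vertices $w$ of the simplex}\}\le\rho|y^{w^*}|+h.
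\end{equation}
By \eqref{eq:good} and $2\lambda\le1/2$, we have $|x^{w^*}|\le2|y^{w^*}|+2\ell/\lambda$. Every vertex $w$ of the simplex has $|x^w|\le|x^{w^*}|+2k$. Hence
\[
\HD(x^w,y^w)\le4\lambda|y^{w^*}|+4\ell+4\lambda k+\ell/\lambda\le4\lambda|y^{w^*}|+2\ell/\lambda.
\]
There are at most $k+1\le2k$ vertices. So the left side of \eqref{eq:few} is at most $2k+8k\lambda|y^{w^*}|+4k\ell/\lambda$, which proves \eqref{eq:few}.

\paragraph{Step 3: interpolating with crashes.}
Let $\beta'(p)$ be the vector of barycentric coordinates of $p$ in $\mathcal T'$, and let $w^*(p)$ be a vertex of largest weight. Define the \emph{margin} of process $i$ by
\[
\mu_i(p)=\beta'_{w^*(p)}(p)-\max\bigl\{\beta'_w(p):a_i^w\ne a_i^{w^*(p)}\bigr\},
\]
where an empty maximum is $0$. If we score each label by the largest weight of a vertex carrying it, then $\mu_i$ is the gap between the two highest scores. So $\mu_i$ is a Lipschitz function of $p$, and it does not depend on how ties are broken in $w^*$. It has two further properties.
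\begin{enumerate}
\item[(M1)] If $\mu_i(p)>0$, then the label $a_i^{w^*(p')}$ is constant for $p'$ near $p$.
\item[(M2)] If process $i$ has the same label at all vertices of a simplex containing $p$, then $\mu_i(p)\ge1/(k+1)$.
\end{enumerate}

For each $i$, choose thresholds $0<\theta_{i,1}<\dots<\theta_{i,n+1}<1/(k+1)$ so that no point $p$ satisfies more than $k$ of the equations $\mu_i(p)=\theta_{i,q}$. Thresholds drawn independently and uniformly from disjoint intervals work almost surely. Indeed, equations that hold at the same point involve distinct processes. For any $k+1$ distinct processes, their margins define a Lipschitz map from the $k$-dimensional set $\Delta$ to $\mathbb R^{k+1}$, and the image of such a map has measure zero.

Now define $\sigma'(p)$ as follows. Start from the configuration $s^{w^*(p)}$ and the actions $y^{w^*(p)}$. Crash each live process $i$ with $\mu_i(p)\le\theta_{i,n+1}$. Deliver the message from $i$ to $q$, if there is one, exactly when $\mu_i(p)>\theta_{i,q}$. The thresholds are increasing, so every message of a process that does not crash is delivered.

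By (M2) and \eqref{eq:few}, this move is legal. Since $y^{w^*(p)}$ is $(\supp w^*(p))$-robust and $\supp w^*(p)\subseteq\supp p$, the configuration $\sigma'(p)$ is $(\supp p)$-safe.

It remains to check that $\sigma'$ is $k$-tame. Fix $p$. Call a process $q$ \emph{critical} if $\mu_q(p)=\theta_{q,n+1}$, or if $\mu_i(p)=\theta_{i,q}$ for some $i$. At most $k$ processes are critical. Let $q$ be any other process.

If $\mu_q(p)<\theta_{q,n+1}$, then coordinate $q$ of $\sigma'$ equals $\dagger$ near $p$. Otherwise $\mu_q(p)>\theta_{q,n+1}$. Then, near $p$, process $q$ is not crashed in this round, and by (M1) its old entry and its action are constant. Consider any sender $i$. If $\mu_i(p)<\theta_{i,q}$, nothing from $i$ reaches $q$ near $p$. If $\mu_i(p)>\theta_{i,q}$, then by (M1) the action of $i$ is constant near $p$, and whatever it sends to $q$ is delivered. So coordinate $q$ of $\sigma'$ is constant near $p$, and $\sigma'$ is a safe simplex at level $j+1$.
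\end{proof}

\end{document}
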